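\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cU{{\mathcal U}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Very twisting scrolls and chains]{Very twisting scrolls and chains of minimal rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every minimal family of rational curves on a Fano manifold with positive second Chern character contains very twisting scrolls. In Picard number one, such a scroll forces the long chains of minimal curves joining two general points to form a rationally connected variety, provided that the curves through one general point do.
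\end{abstract}

\subjclass[2020]{Primary 14J45; Secondary 14M22, 14N05}
\maketitle

\section{Introduction}

The inequality $d^2\leq N$ singles out a class of hypersurfaces of degree $d$ in $\P^N$ in several ways. Arithmetically, it is the range in which the theorem of Tsen and Lang gives rational points over the function field of a complex surface. In terms of characteristic classes, it says that the hypersurface is \emph{$2$-Fano}: it is Fano, and $\ch_2=\frac12(c_1^2-2c_2)$ has positive degree on every surface. From the point of view of rational curves, it guarantees that the general such hypersurface contains a \emph{very twisting scroll} \cite{St}. This is a rational family of pointed lines which deforms very freely, a two-dimensional counterpart of a very free curve.

Very twisting surfaces were introduced by Harris and Starr \cite{HS}. They are at the center of the theorem of de Jong, He and Starr on rational sections of fibrations over surfaces \cite{dJHS}, which asks three things of the geometric generic fiber:
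\begin{enumerate}
\item the lines through a general point form a rationally connected variety;
\item so do the long chains of free lines joining two general points;
\item there exists a very twisting scroll.
\end{enumerate}
De Jong and Starr proposed the positivity of $\ch_2$ as the intrinsic reason behind properties of this kind (\cite{dJS1}, \cite{dJS2}), and Araujo and Castravet proved that it makes each component of the variety in (1) a Fano manifold \cite{AC}. This paper deals with the problem of whether it also implies (2) and (3).

These two conditions have been verified one class of varieties at a time, the third being usually the hardest. They hold for rational homogeneous spaces of Picard number one \cite{dJHS}. Complete intersections were treated by de Jong and Starr \cite{dJS3} and by DeLand, who found very twisting scrolls in the whole $2$-Fano range when the variety of lines is smooth \cite{DeL}. DeLand also gave a general criterion, which starts from a given twisting scroll and requires an unobstructedness hypothesis. For recent work on hypersurfaces of orthogonal Grassmannians and on horospherical varieties, see \cite{Gh} and \cite{Hor}.

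We prove that (3) holds for every minimal family of rational curves on every $2$-Fano manifold, whatever its Picard number (Theorem \ref{thm:A}). We then show that, on any Fano manifold of Picard number one, (2) is a consequence of (1) and (3), so that it may be dropped from the list (Theorem \ref{thm:B}). We do not prove the connectedness contained in (1), which remains a hypothesis in the second statement.

The construction of the scrolls rests on a comparison of slopes. Along the variety $Y$ of minimal curves through a point, the positivity of $\ch_2$ says that the slope of $T_Y$ exceeds one half of the natural polarization. Zak's theorem on tangencies extends this bound to all the quotients of $T_Y$, and that is exactly what is needed to smooth a comb into a very twisting scroll. In turn, one such scroll bounds the dimension of the maximal rationally connected quotient of the space of chains, independently of their length. Lengthening the chains then produces a non-uniruled fibration over the manifold, to which the minimal curves lift. A Hodge theoretic argument shows that its fibers are points.

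Section \ref{sec:prelim} fixes the notation, collects some facts on non-uniruled fibrations and states the results. The bound on slopes is obtained in Section \ref{sec:slopes} and is used in Section \ref{sec:scrolls} to build the scrolls. Section \ref{sec:lift} studies fibrations to which minimal curves lift, and Section \ref{sec:chains} applies this to the spaces of chains.

\section{Preliminaries}\label{sec:prelim}

\subsection{Rational curves: notation}

We work over $\C$, and $\P(V)$ is the space of lines in $V$. A variety is called rationally connected, or uniruled, if it is irreducible and its smooth projective models have that property. A point is rationally connected and is not uniruled.

We use the deformation theory of \cite[II.3, II.7]{Ko1} freely. In particular, a rational curve through a very general point is free, a general deformation of a free curve avoids a given subset of codimension two, and trees of free curves can be smoothed. By \cite{GHS}, a rationally connected fibration over a curve has a section. Hence a fibration with rationally connected base and general fiber is rationally connected, and the base of the maximal rationally connected (MRC) fibration of a variety is not uniruled.

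Let $X$ be a Fano manifold of dimension $n$. A \emph{minimal family} on $X$ is a component $\cM$ of $\operatorname{RatCurves}^n(X)$, with universal $\P^1$-bundle $\pi:\cU\to\cM$ and evaluation $q:\cU\to X$, such that $\cM_x:=q^{-1}(x)$ is nonempty and proper for general $x$. Let $\cM^\circ\subset\cM$ be the open set of free curves, and $\cU^\circ=\pi^{-1}(\cM^\circ)$. On $\cU^\circ$ the morphism $q$ is smooth. We denote its relative dimension by $p$, and the two relative tangent bundles on $\cU^\circ$ by $T_q$ and $T_\pi$. For general $x$ we have $\cM_x\subset\cU^\circ$.

The general curve $\ell$ of $\cM$ is \emph{standard}, that is, immersed with normal bundle $N_\ell\cong\cO(1)^p\oplus\cO^{n-p-1}$ (\cite[IV.2.9]{Ko1}). Regarding $\ell$ as a fiber of $\pi$, we get
\begin{equation}\label{eq:Tq}
T_q|_\ell\cong\ker\big(H^0(N_\ell)\otimes\cO\to N_\ell\big)\cong\cO(-1)^p.
\end{equation}

\subsection{Non-uniruled fibrations}

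The next three lemmas are known. We indicate how they follow from the literature.

\begin{lemma}\label{lem:psef}
Let $f:G\to B$ be a surjective morphism of projective manifolds. If the components of its general fiber are not uniruled, then $K_{G/B}$ is pseudoeffective.
\end{lemma}

\begin{proof}
Let $\cF=\ker df$. The divisor $K_{G/B}+c_1(\cF)$ is effective. If $K_{G/B}$ were not pseudoeffective, $\cF$ would therefore have positive degree on a movable class \cite{BDPP}. Its maximal destabilizing subsheaf would be a foliation of positive minimal slope, and such a foliation has rationally connected algebraic leaves \cite[Theorem 1.1]{CP}. The fibers would then be uniruled.
\end{proof}

\begin{lemma}\label{lem:eff}
If a pseudoeffective divisor $D$ on a projective manifold $G$ has degree zero on a very free rational curve $C$, then $|mD|\neq\emptyset$ for some $m>0$.
\end{lemma}

\begin{proof}
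Let $A$ be ample. The deformations of $C$ through a general point dominate $G$, so a nonzero section of $mD+A$ has multiplicity at most $A\cdot C$ at that point. Thus $h^0(mD+A)$ is bounded in $m$. By \cite[V.1.11, V.1.12]{Na}, $D$ is numerically equivalent to an effective real divisor, whose coefficients may be taken to be rational. Since $G$ is rationally connected, numerical and linear equivalence coincide.
\end{proof}

\begin{lemma}\label{lem:count}
Up to birational modification of the target, a variety $V$ has at most countably many dominant rational maps $\varphi:V\dashrightarrow B$ with irreducible general fiber and $B$ not uniruled.
\end{lemma}

\begin{proof}
We may take $V$ and $B$ smooth and projective. Resolve $\varphi$ by a sequence of smooth blowups $\widetilde V\to V$, whose fibers are chain connected by rational curves. No rational curve passes through a very general $b\in B$. Hence, if the fiber over $v\in V$ meets the preimage of $b$, it is contracted to $b$, and $\varphi$ is regular at $v$. The very general fiber of $\varphi$ is then a projective submanifold of $V$ with trivial normal bundle. It follows that the fibers are dense in a component of the Hilbert scheme of $V$, and this component determines $\varphi$.
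\end{proof}

\subsection{Scrolls and chains}\label{ssec:chains}

A \emph{very twisting scroll} in $\cM$ is a morphism $\zeta:\P^1\to\cU^\circ$ such that $q\circ\zeta$ is free and both $\zeta^*T_q$ and $\zeta^*T_\pi$ are ample. The ruled surface itself is the pullback of $\pi$ by $\pi\circ\zeta$, and $\zeta$ marks a section of it. For families of lines, this is the notion used in \cite{dJHS}.

Let $\cC_1=\cU^\circ\times_{\cM^\circ}\cU^\circ$ be the space of free curves of $\cM$ with two marked points, which are allowed to coincide. The space of \emph{chains} of length $k$ is
$$
\cC_k=\cC_1\times_X\dots\times_X\cC_1\qquad(k\text{ factors}),
$$
where each link ends at the point where the next one starts. The endpoint maps $e_0,e_k:\cC_k\to X$ are smooth.

Assume that $\cM_x$ is rationally connected for general $x$. The map that forgets the last link is smooth, and its general fiber is a $\P^1$-bundle over some $\cM_y$. By induction, $\cC_k$ is irreducible, and the general fibers of $e_0$ and $e_k$ are rationally connected. If moreover $X$ has Picard number one, then $(e_0,e_k):\cC_k\to X\times X$ is dominant for $k\geq n$ (\cite[IV.4.14]{Ko1}).

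\subsection{Statement of the main theorems}

\begin{theorem}\label{thm:A}
Let $X$ be a $2$-Fano manifold and $\cM$ a minimal family on $X$. For every integer $c\geq1$ there is a very twisting scroll $\zeta$ in $\cM$ such that $\zeta^*T_\pi$ and all the summands of $\zeta^*T_q$ have degree at least $c$.
\end{theorem}

\begin{theorem}\label{thm:B}
Let $X$ be a Fano manifold of Picard number one, and $\cM$ a minimal family on $X$. Assume that $\cM$ contains a very twisting scroll, and that $\cM_x$ is rationally connected for general $x$. Then:
\begin{enumerate}
\item[(i)] for every $k\gg0$, the general fiber of $\cC_k\to X\times X$ is rationally connected;
\item[(ii)] if $\cM$ is proper, its curves have degree one with respect to the ample generator of $\Pic(X)$.
\end{enumerate}
\end{theorem}

Part (ii) answers, for these manifolds, Koll\'ar's question on the existence of lines (\cite[V.1.13]{Ko1}). On a $2$-Fano manifold the components of $\cM_x$ are Fano \cite{AC}, hence rationally connected, so the two theorems can be combined.

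\begin{corollary}
Let $\cM$ be a minimal family on a $2$-Fano manifold of Picard number one. If $\cM_x$ is connected for general $x$, then {\rm(i)} and {\rm(ii)} hold.
\end{corollary}

\begin{remark}
The hypothesis of Theorem \ref{thm:A} is necessary when $p\geq1$ and $b_4(X)=1$. Indeed, the Grothendieck--Riemann--Roch theorem for $\pi$ gives
$$
c_1(T_q)+\tfrac p2\,c_1(T_\pi)=\pi^*\pi_*q^*\ch_2(X)
$$
on $\cU^\circ$ (compare \cite{dJS2}, \cite{AC}). So $\ch_2(X)$ is positive on the surface swept out by a very twisting scroll.
\end{remark}

\section{Projective geometry of the curves through a point}\label{sec:slopes}

Let $X$ be $2$-Fano, assume that $p\geq1$, and let $Y$ be a connected component of $\cM_x$, for $x$ general. The tangent map $Y\to\P(T_xX)$ is a finite morphism \cite{Ke}, and it pulls $\cO(1)$ back to $L:=T_\pi^{-1}|_Y$. So $L$ is ample and globally generated. We need the following results of \cite[Sections 1 and 4]{AC}: the divisor $-2K_Y-pL$ is ample, and one of these possibilities holds.
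\begin{itemize}
\item[(a)] $Y$ is rational homogeneous.
\item[(b)] $p=2m+1$, $Y$ is the blowup of $\P^p$ along a $\P^{m-1}$, and $-K_Y=(m+1)L$.
\item[(c)] $\Pic(Y)=\Z L$, and $Y$ is not a projective space.
\end{itemize}
This section is devoted to the proof of the next statement.

\begin{proposition}\label{prop:curve}
There is a nonconstant morphism $\gamma:\P^1\to Y$ such that every summand of $\gamma^*T_Y$ has degree greater than $\frac12\deg\gamma^*L$.
\end{proposition}

\subsection{From slopes to splitting types}

We first reduce the proposition to an inequality for sheaves. The argument is of Grauert--M\"ulich type, as in \cite{PRT} and \cite{LR}. The gluing that makes the fibers of the evaluation irreducible goes back to Koll\'ar \cite{Ko2}.

\begin{lemma}\label{lem:GM}
Proposition \ref{prop:curve} holds if $Y$ contains a free rational curve $C$ such that every nonzero torsion free quotient $\cQ$ of $T_Y$ satisfies
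\begin{equation}\label{eq:slope}
2\,c_1(\cQ)\cdot C>\rk(\cQ)\,L\cdot C.
\end{equation}
\end{lemma}

\begin{proof}
Consider the free locus of the component of $\Hom(\P^1,Y)$ containing the normalization of $C$. Let $W_1,\dots,W_r$ be the components of its fiber over a general point $y$, under evaluation at $0$. Fix a multiple $m>p^2$ of $r$. To the constant map $\P^1\to\{y\}$ attach $m$ curves at distinct points of $\P^1\setminus\{0\}$, taking $m/r$ of them from each $W_i$.

These combs form an irreducible family for each general $y$, and their definition does not depend on the order of the $W_i$. They are smooth points of the space of stable maps to $Y\times\P^1$. As $y$ varies they therefore lie in a single component of its smooth locus, and they give a rational section of the Stein factorization of the evaluation at $0$ on that component. Smoothing them, we obtain a component $W$ of the space of free morphisms $\P^1\to Y$ of class $m[C]$, for which $u:W\times\P^1\to Y$ has irreducible general fibers.

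Let $\gamma\in W$ be general, and write $\gamma^*T_Y=\bigoplus\cO(a_i)$, with $a_1\geq\dots\geq a_p\geq0$. Let $j$ be the largest index with $a_j-a_{j+1}\geq2$, or $j=0$ if there is none. The first $j$ summands form a subbundle $E\subset u^*T_Y$ over an open set of $W$. Its derivative along the fibers of $u$ is a homomorphism
$$
T_u\longrightarrow E^\vee\otimes(u^*T_Y/E).
$$
On $\{\gamma\}\times\P^1$ the source is an extension of $T_{\P^1}$ by the kernel of $H^0(\gamma^*T_Y)\otimes\cO\to\gamma^*T_Y$, so its summands have degree at least $-1$. Those of the target have degree at most $-2$. Hence the derivative vanishes, and $E$ is generically the pullback of a saturated subsheaf of $T_Y$.

The corresponding quotient $\cQ$ is locally free along $\gamma$, and $\gamma^*\cQ=\bigoplus_{i>j}\cO(a_i)$. Put $e=\deg\gamma^*L$. Both sides of (\ref{eq:slope}) are integers, so the average of $a_{j+1},\dots,a_p$ is at least $e/2+m/(2p)$. Consecutive ones differ by at most one, and thus
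$$
a_p\geq\frac e2+\frac m{2p}-\frac{p-1}2>\frac e2.\qedhere
$$
\end{proof}

\subsection{Lines on $Y$}

Here we deal with case (c). The use of Zak's theorem to control subsheaves of the tangent bundle is due to Hwang (see \cite[Section 2]{Hw}), and the argument on the Frobenius bracket to Hwang and Mok \cite{HM}.

\begin{lemma}\label{lem:zak}
Let $Z\subset\P(D)$ be smooth, irreducible and nondegenerate, with affine cone of dimension $h$. Let $K\subsetneq D$ be a subspace, and $s$ the dimension of the image of the cone in $D/K$. If $s<\dim D/K$, then $2h\leq\dim K+2s$.
\end{lemma}

\begin{proof}
The general fiber of the projection of $Z$ from $\P(K)$ has dimension $h-s$. Along it, the affine tangent spaces of $Z$ lie in a fixed proper subspace $M\subset D$, of dimension $\dim K+s$. By the theorem on tangencies \cite[I.1.8]{Za}, the locus where $\P(M)$ is tangent to $Z$ has dimension at most $\dim M-h$.
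\end{proof}

\begin{lemma}\label{lem:slope}
In case {\rm(c)} the manifold $Y$ is covered by rational curves $C$ with $L\cdot C=1$, and these satisfy {\rm(\ref{eq:slope})}.
\end{lemma}

\begin{proof}
Write $-K_Y=iL$, so that $2i\geq p+1$. As $Y$ is not a projective space, the curves of a minimal family on $Y$ have anticanonical degree at most $p$ \cite{CMSB}. They have then $L$-degree one. We fix such a family and call its members lines.

Let $y\in Y$ be general. The finite morphism given by $|L|$ is an immersion at $y$, and maps each line $C\ni y$ isomorphically onto a straight line. Hence $C$ is determined by its tangent direction at $y$. Moreover its normal bundle is a subsheaf of a sum of copies of $\cO(1)$, so $C$ is standard. Consequently the tangent map embeds the variety of lines through $y$ as a smooth, possibly disconnected, subvariety $Z\subset\P(T_yY)$. Its affine tangent space at $[C]$ is the fiber $T^+_C\subset T_yY$ of the ample part of $T_Y|_C$ (\cite[Section 1]{Hw}). The dimension $h=i-1$ of $T_C^+$ satisfies
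\begin{equation}\label{eq:h}
2h\geq p-1.
\end{equation}

Every nonzero torsion free quotient of $T_Y$ has positive degree, because $Y$ has Picard number one and contains very free curves. It follows that \emph{the general line is not tangent to any foliation of rank smaller than $p$}. Indeed, it lies in the regular locus of the foliation, and the Bott connection would make the normal sheaf trivial along it.

Suppose that (\ref{eq:slope}) fails. Then it fails for the last quotient $\cQ=T_Y/\cF$ of the Harder--Narasimhan filtration. Its rank $r$ is smaller than $p$, since $2i>p$. The slopes of $\cF$ are greater than the positive slope of $\cQ$, so the bracket $\bigwedge^2\cF\to\cQ$ vanishes and $\cF$ is a foliation.

For a general line $C\ni y$, let $s$ be the rank of $T_C^+\to\cQ_y$. The bundle $\cQ|_C$ is nef and has at least $s$ positive summands. One of them has degree at least two, since $T_C\to\cQ|_C$ is not zero. Thus $c_1(\cQ)\cdot C\geq s+1$, and
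\begin{equation}\label{eq:s}
s\geq1,\qquad 2s+2\leq r.
\end{equation}

Let $Z'$ be a component of $Z$, and $\P(D)$ its span. If the image of $D$ in $\cQ_y$ had dimension greater than $s$, then Lemma \ref{lem:zak}, with $K=D\cap\cF_y$, would give
$$
2h\leq p-r+2s\leq p-2,
$$
contradicting (\ref{eq:h}). So this image has dimension $s$, and $Z'\cap\P(\cF_y)$ is cut out in $Z'$ by $s$ linear equations. By (\ref{eq:h}) and (\ref{eq:s}),
$$
2(h-1-s)\geq p-r-1=\dim\P(\cF_y).
$$
Therefore any two components of $Z$ meet, and $Z$ is irreducible.

The spaces $D$ now define a distribution $\cD\subset T_Y$, of rank at most $p-r+s\leq p-3$. The lines are tangent to $\cD$, so it is not integrable. Composing its Frobenius bracket at $y$ with a suitable linear form, we get a nonzero alternating form on $D$. Let $K$ be its kernel. The union of the lines through another general point of $C$ is, near $y$, an integral manifold of $\cD$ with tangent space $T^+_C$. So $T^+_C$ is isotropic, and its image in $D/K$ has dimension at most $\frac12\dim D/K$. Lemma \ref{lem:zak} gives $2h\leq\dim D\leq p-3$, which again contradicts (\ref{eq:h}).
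\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
Case (c) follows from Lemmas \ref{lem:GM} and \ref{lem:slope}.

In case (a), $Y$ is K\"ahler--Einstein, so $T_Y$ is semistable with respect to $-K_Y$. The class $(-K_Y)^{p-1}$ is a nonnegative combination of Schubert curves, hence it is proportional to the class of a free rational curve $C$. For every quotient $\cQ$ we get
$$
\frac{c_1(\cQ)\cdot C}{\rk\cQ}\geq\frac{-K_Y\cdot C}p>\frac{L\cdot C}2,
$$
and Lemma \ref{lem:GM} applies.

In case (b), take a rational normal curve of degree $p$ disjoint from the center of the blowup. On it, $L$ has degree $2p$ and $T_Y\cong\cO(p+1)^p$.
\end{proof}

\section{Construction of very twisting scrolls}\label{sec:scrolls}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $p=0$, a multiple cover of a general fiber of $\pi$ has the required properties, so let $p\geq1$. Compose the curve of Proposition \ref{prop:curve} with a cover of degree $3c$. We get $\gamma:\P^1\to Y\subset\cM_x$ and an integer $a$ such that all the summands of $\gamma^*T_Y$ have degree at least $a$, and
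$$
2a-e\geq3c,\qquad\text{where } e=\deg\gamma^*L.
$$
After a small deformation, the general point of $\gamma$ parametrizes a standard curve. Put $j=a-c$, and choose distinct points $t_1,\dots,t_j\in\P^1$ with this property.

Let $\Sigma$ be the blowup of $\P^1\times\mathbb A^1$ at the points $(t_i,0)$, with exceptional curves $E_i$, and let $\Sigma_0=C_0\cup E_1\cup\dots\cup E_j$ be its fiber over $0$. Map $C_0$ to $\cU^\circ$ by $\gamma$, and $E_i$ isomorphically onto the fiber of $\pi$ through $\gamma(t_i)$. The fibers of $q$ and of $\pi$ have trivial normal bundles, so the pullback of $T_{\cU^\circ}$ is nef on every component of $\Sigma_0$, and has no first cohomology. Our map extends therefore to a morphism $\Phi:\Sigma\to\cU^\circ$, after replacing $\mathbb A^1$ by an \'etale neighborhood of $0$. Let $\zeta$ be the restriction of $\Phi$ to a general fiber.

A bundle on $\Sigma_0$ has no first cohomology if it is nef on each $E_i$ and its summands on $C_0$ have degree at least $-1$. Write $\cO(1)$ for the pullback of $\cO_{\P^1}(1)$ to $\Sigma$. The bundle
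$$
\Phi^*T_q\otimes\cO_\Sigma(-E_1-\dots-E_j)\otimes\cO(-c-1)
$$
is trivial on each $E_i$, by (\ref{eq:Tq}), and its summands on $C_0$ have degree at least $a-j-c-1=-1$. By semicontinuity, the summands of $\zeta^*T_q$ have degree at least $c$. The same argument, applied to $\Phi^*q^*T_X\otimes\cO(-1)$, shows that $q\circ\zeta$ is free. Finally,
$$
\deg\zeta^*T_\pi=2j-e=2a-e-2c\geq c.\qedhere
$$
\end{proof}

\section{Fibrations to which minimal curves lift}\label{sec:lift}

From now on $X$ is a Fano manifold of Picard number one, and $\cM$ is a minimal family with $\cM_x$ rationally connected for general $x$. If $G$ is a variety and $f:G\to X$ is surjective, then $G\times_X\cU^\circ$ is irreducible. We say that $\cM$ \emph{lifts} to $G$ if, for its general point $(z,\ell)$, the morphism $\ell\to X$ lifts to a morphism $\ell\to G$ sending the marked point to $z$. Our aim is to prove:

\begin{proposition}\label{prop:product}
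Let $G$ be a projective manifold, and $f:G\to X$ a surjective morphism whose general fiber $F$ is irreducible and not uniruled. If $\cM$ lifts to $G$, then $G$ is birational to $X\times F$. In particular, if $G$ is rationally connected, $F$ is a point.
\end{proposition}

We treat two extreme cases first.

\begin{lemma}\label{lem:finite}
Let $X'\to X$ be a finite surjective morphism from a normal variety. If $\cM$ lifts to $X'$, then $X'=X$.
\end{lemma}

\begin{proof}
For general $\ell$, all the components of $X'\times_X\ell$ are sections. If the branch divisor were nonempty it would be ample, and $\ell$ would meet it transversally at general points. Then $X'\times_X\ell$ would be a smooth curve ramified over $\ell$, which is absurd. So the cover is \'etale, and it is trivial because $X$ is simply connected.
\end{proof}

\begin{lemma}\label{lem:hodge}
Let $G$ be a projective manifold, and $f:G\to X$ a surjective morphism of relative dimension $g$ such that the components of its general fiber are not uniruled. If the smooth locus of $f$ contains a very free rational curve $C$ on which $T_{G/X}$ is trivial, then $g=0$.
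\end{lemma}

\begin{proof}
By Lemmas \ref{lem:psef} and \ref{lem:eff}, there is a divisor $N\in|mK_{G/X}|$ for some $m>0$. Replacing $C$ by a general deformation, we may assume that it is disjoint from $N$. Let $G'$ be a resolution of a component of the cyclic cover defined by $N$, chosen to be \'etale over $G\setminus N$, and let $f':G'\to X$ be the induced map. Then $K_{G'/X}$ has a nonzero section $\eta$. The curve $C$ lifts to a very free curve $C'$, lying in the smooth locus of $f'$, on which $T_{G'/X}$ is trivial. In particular $G'$ is rationally connected.

Over the open set $X^\circ$ above which $f'$ is smooth, $\eta$ gives a holomorphic $g$-form $\eta_x$ on each fiber. The classes of these forms define a section $[\eta]$ of $R^gf'_*\C\otimes\cO_{X^\circ}$. We claim that it is flat.

Take $C'$ general, and let $b:\P^1\to X$ be its composition with $f'$. Then $C'$ is a section of $G'\times_X\P^1\to\P^1$, with trivial normal bundle. Its deformations with the same property are parametrized by a smooth $g$-dimensional variety $S^\circ$, and the evaluation
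$$
\Psi:S^\circ\times\P^1\longrightarrow G'\times_X\P^1
$$
is \'etale. Hence $\Psi^*\eta$ is a section of the pullback of $K_{S^\circ}$, and so $\theta=\Psi_t^*\eta_{b(t)}$ does not depend on $t\in\P^1$. Being the pullback of a holomorphic form by a rational map, $\theta$ extends to a smooth projective compactification $S$ of $S^\circ$.

For $t$ in a dense open set, the closures of the graphs of the $\Psi_t$ form an algebraic family of correspondences. They induce a flat family of maps $H^g(S,\C)\to H^g(G'_{b(t)},\C)$. These maps send $[\theta]$ to the class of the trace of $\theta$, which equals $\deg(\Psi_t)\,\eta_{b(t)}$ on the component of the fiber containing $C'(t)$. On that component, therefore, the covariant derivative of $[\eta]$ in the direction $b'(t)$ is zero. As $C'$ is very free, its $1$-jet at $t$ is general, and the claim follows.

By the global invariant cycle theorem \cite[4.1.1]{De}, $[\eta_x]$ is in the image of the restriction $H^g(G',\C)\to H^g(G'_x,\C)$. This is a morphism of Hodge structures, so $G'$ carries a nonzero holomorphic $g$-form. Since $G'$ is rationally connected, $g=0$.
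\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:product}]
Fix an irreducible family of lifts dominating $G\times_X\cU^\circ$. Let $\tilde\ell$ be a general member, lying over $\ell$. By generic smoothness $G\times_X\ell$ is smooth, so its section $\tilde\ell$ lies in the smooth locus of $f$. The lifts of $\ell$ cover $G\times_X\ell$, hence $T_{G/X}|_{\tilde\ell}$ is nef. Its degree is at most zero by Lemma \ref{lem:psef}, so it is trivial.

Let $\rho:G\dashrightarrow R$ be the quotient of $G$ by chains of general lifts, with $R$ smooth and projective (\cite[IV.4]{Ko1}). This means that $\rho$ contracts the general lift, that its general fiber $\Lambda^\circ$ is irreducible, and that two general points of $\Lambda^\circ$ are joined by a chain of general lifts. The general lift avoids the indeterminacy locus of $\rho$, being free. The closure of $f(\Lambda^\circ)$ contains the general chain of curves of $\cM$ starting at one of its general points, so it is $X$. Thus $(f,\rho):G\dashrightarrow X\times R$ is dominant.

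Along $\tilde\ell$, the map $T_{G/X}\to\rho^*T_R$ is a generically surjective homomorphism of trivial bundles. It is then surjective, with trivial kernel. In other words, $\Lambda^\circ\to X$ is smooth along the general lifts contained in $\Lambda^\circ$, and its relative tangent bundle is trivial on them. Smoothing the chains of lifts that start at a fixed general point, we obtain a very free curve in $\Lambda^\circ$ with the same two properties.

The general fibers of $\Lambda^\circ\to X$ pass through very general points of the fibers of $f$, so their components are not uniruled. Lemma \ref{lem:hodge}, applied to a smooth compactification of $\Lambda^\circ$ over $X$, shows that $\Lambda^\circ\to X$ is generically finite. Lemma \ref{lem:finite}, applied to its Stein factorization, shows that it is birational. Hence $(f,\rho)$ is birational, and $R$ is birational to $F$.
\end{proof}

\section{Quotients of the spaces of chains and conclusion}\label{sec:chains}

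We keep the assumptions of Section \ref{sec:lift}, and suppose also that $\cM$ contains a very twisting scroll $\zeta$. Fix a very general point $x\in X$, and set $V_k=e_0^{-1}(x)\subset\cC_k$. This variety is smooth and rationally connected, and $e_k:V_k\to X$ is dominant for $k\geq n$. We write $V_k(z)$ for its fiber over $z$, and similarly for other varieties over $X$. Concatenation of chains identifies $V_{k+j}$ with $V_k\times_X\cC_j$.

\begin{lemma}\label{lem:irred}
There is an integer $k_0$ such that $V_k(z)$ is irreducible for $k\geq k_0$ and general $z$.
\end{lemma}

\begin{proof}
For $k\geq n$, let $X_k$ be the normalization of $X$ in the algebraic closure of $\C(X)$ in $\C(V_k)$. Since $V_k$ is normal, $e_k$ factors through a morphism $V_k\to X_k$.

The chains whose last link has coincident marked points form a divisor $V_k\times_X\cU^\circ\subset V_{k+1}$. It dominates $X$, hence also $X_{k+1}$. As $\cM_z$ is irreducible, we get a surjection $X_k\to X_{k+1}$ over $X$, which is an isomorphism for $k\gg0$. Moving the endpoint along the last link, we see that $\cM$ lifts to $X_{k+1}$. We conclude by Lemma \ref{lem:finite}.
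\end{proof}

For $k\geq k_0$, let $\mu_k:V_k\dashrightarrow Q_k$ be the relative MRC fibration of $V_k$ over $X$, and put $\delta_k=\dim Q_k-n$. We want to prove that $\delta_k=0$ for large $k$. The scroll is used only in the following estimate.

\begin{lemma}\label{lem:bound}
For every $k\geq k_0$ we have $\delta_k+n\leq\deg(q\circ\zeta)^*T_X$.
\end{lemma}

\begin{proof}
Let $\mu:\cC_k\dashrightarrow Q$ be the relative MRC fibration over $X\times X$, with $Q$ smooth and projective, and let $h_0,h_k:Q\to X$ be the two projections. The relative dimension of $h_0$ is $\delta_k+n$.

Consider the curve $\P^1\to\cC_k$ all of whose links are equal to $(\zeta,\zeta)$. On it, the relative tangent bundle $T_{e_0}$ is an iterated extension of copies of $\zeta^*T_q$ and $\zeta^*T_\pi$, so it is ample. Both endpoints describe the free curve $q\circ\zeta$. In particular our curve is free.

Let $\beta$ be a general deformation of it. Then $\beta$ lies in the domain of $\mu$, and $h_0$ is smooth along $\mu\circ\beta$, because $e_0=h_0\circ\mu$ is smooth. The map $\beta^*T_{e_0}\to(\mu\circ\beta)^*T_{h_0}$ is generically surjective. Hence its target is ample, and has degree at least $\delta_k+n$. The curves $\mu\circ\beta$ cover $Q$, so Lemma \ref{lem:psef} gives
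$$
0\leq\deg(\mu\circ\beta)^*K_{Q/X\times X}=\deg(q\circ\zeta)^*T_X-\deg(\mu\circ\beta)^*T_{h_0}.\qedhere
$$
\end{proof}

\subsection{Extending a chain}

We now isolate the part of $Q_k$ that can still be detected after the chains are extended. Let $k\geq k_0$ and $j\geq0$. A very general chain $\lambda\in\cC_j$, going from $z$ to $y$, defines a rational map
\begin{equation}\label{eq:append}
V_k(z)\xrightarrow{\ \text{append }\lambda\ }V_{k+j}(y)\dashrightarrow Q_{k+j}(y).
\end{equation}
Its image contains a very general point of $Q_{k+j}(y)$, so it is not uniruled. The same is then true of the base of its Stein factorization. By Lemma \ref{lem:count} there are only countably many such fibrations of $V_k(z)$, while the chains starting at $z$ form an irreducible variety. Therefore the fibration of $V_k(z)$ defined by (\ref{eq:append}) \emph{does not depend on the general chain $\lambda$ starting at $z$}.

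Letting $z$ vary, we obtain a foliation with algebraic leaves $\cF_{k,j}\subset T_{V_k/X}$. At a general point $c\in V_k$ it consists of the vectors $v$ such that $d\mu_{k+j}(v,0)=0$ at $(c,\lambda)$, for one, or equivalently every, general $\lambda$. In particular $\cF_{k,0}$ is the foliation defined by $\mu_k$.

A dominant rational map onto a non-uniruled variety factors through the MRC fibration. Applying this to the addition of one link to $V_{k+j}(y)$, we get $\cF_{k,j}\subset\cF_{k,j+1}$. Let $\cF_k$ be the value of $\cF_{k,j}$ for $j\gg0$, and $G_k\to X$ a smooth projective model of its space of leaves. The variety $G_k$ is rationally connected, being dominated by $V_k$. Its general fiber over $X$ is irreducible and not uniruled, of dimension $g_k\leq\delta_k$.

\begin{proposition}\label{prop:zero}
There exists $k\geq k_0$ such that $g_k=0$.
\end{proposition}

\begin{proof}
Let $(c,\lambda)$ be a general point of $V_k\times_X\cC_1=V_{k+1}$, the link $\lambda$ going from $z$ to $y$. By definition, a vector $v$ of $T_{V_k/X}$ at $c$ lies in $\cF_{k,j+1}$ if and only if $(v,0)$ lies in $\cF_{k+1,j}$. Taking $j$ large, we see that appending $\lambda$ induces a rational map
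$$
G_k(z)\dashrightarrow G_{k+1}(y)
$$
which is generically finite onto its image. So the sequence $g_k$ is nondecreasing. It is bounded by Lemma \ref{lem:bound}, and we may choose $k$ with $g_k=g_{k+1}$.

For this $k$ the maps above are dominant. Hence so is the map $V_{k+1}\dashrightarrow G_{k+1}\times_X\cU^\circ$ that records the leaf through a chain, together with its last link marked at the endpoint. Moving the endpoint along that link gives a lift of the link to $G_{k+1}$. Thus $\cM$ lifts to $G_{k+1}$, and Proposition \ref{prop:product} yields $g_{k+1}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $k$ be as in Proposition \ref{prop:zero}, so that $\cF_{k,j}=T_{V_k/X}$ for all large $j$. Then $\mu_{k+j}$ is constant on the general fibers of $V_{k+j}\to\cC_j$, which are irreducible by Lemma \ref{lem:irred}. It follows that $Q_{k+j}(y)$ is dominated by $e_j^{-1}(y)\subset\cC_j$. This variety is rationally connected (see Section \ref{ssec:chains}), whereas $Q_{k+j}(y)$ is not uniruled. So $Q_{k+j}(y)$ is a point, and (i) is proved.

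Assume now that $\cM$ is proper. Let $H$ be the ample generator of $\Pic(X)$, and $d$ its degree on the curves of $\cM$. The first projection $\operatorname{pr}:\cU\times_\cM\cU\to\cU$ is a $\P^1$-bundle, with the diagonal $\Delta$ as a section. The divisor $e_1^*H-d\Delta$ is trivial on its fibers, so it is the pullback of its own restriction to $\Delta$. This gives
$$
e_1^*H-e_0^*H\sim d\,\big(\Delta-\operatorname{pr}^*(\Delta|_\Delta)\big).
$$

Take $k\gg0$. Since $\cM$ is proper, $V_k$ has a smooth projective model $V$ on which each link extends to a morphism to $\cU\times_\cM\cU$. Let $e:V\to X$ be the endpoint map. Adding the relations above over all the links, we get $e^*H\sim dE$ for some divisor $E$.

By (i), the general fiber of $e$ is rationally connected, so its Picard group has no torsion and $E$ is trivial on it. We may then choose $E$ with no component dominating $X$. A rational function with divisor $dE-e^*H$ is constant on the general fiber. Hence $dE=e^*H'$ as divisors, for some $H'\sim H$.

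Let $\Gamma\subset X$ be a general complete intersection curve. It meets every component of $H'$ transversally, at general points. By \cite{GHS}, $e$ has a section over $\Gamma$. Restricting the equality $dE=e^*H'$ to this section, we find that $d$ divides all the coefficients of $H'$. Since $H$ generates $\Pic(X)$, we conclude that $d=1$.
\end{proof}

\end{document}
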